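\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hb}{H_{cb}}
\newcommand{\Hc}{H_{c}}
\newcommand{\area}{\mathcal S}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1.} {\em #2}\medskip}
\newcommand{\pf}{\noindent{\em Proof}: }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Triangular loops and the bounded cohomology\\[0.2cm] of rank-one Lie groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
\noindent
Monod has asked whether the continuous bounded cohomology of a connected semisimple Lie group with finite centre coincides with its continuous cohomology. We prove that it does, in every degree, for all simple groups of real rank one and for their products. Thus $\Hb^k(SL(2,\R))=0$ for all $k\ge3$, and the bounded cohomology ring of $SU(n,1)$ is generated by the symplectic area of triangles.

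The method attaches to a bounded cocycle an additive transport along geodesics, and studies the excess of this transport around a triangular loop. One argument serves the real, complex, quaternionic and octonionic hyperbolic spaces. The steps are: 1) Reduction of a cocycle to an invariant form and an integral along one side, 2) A loop equation for this integral, 3) A bound for the loop excess when the vertices are nearly collinear, 4) Replacement of arbitrary simplices by nearly collinear ones, and 5) The resulting cohomology rings.
\end{abstract}

\section{Introduction}

Let $G$ be a connected semisimple Lie group with finite centre and $X$ its symmetric space. A continuous $G$-invariant function of $k+1$ points of $X$ is a {\em cocycle} if its alternating sum over the faces of every $(k+2)$-tuple vanishes. The area of a hyperbolic triangle is the first example. Cocycles modulo coboundaries form the continuous cohomology $\Hc^k(G)$, which is well understood: it is the space of invariant $k$-forms on $X$. If both the cocycles and their primitives are required to be bounded, one gets the continuous bounded cohomology $\Hb^k(G)$. This is the theory behind Milnor--Wood inequalities, simplicial volume and many rigidity theorems. Forgetting boundedness defines the {\em comparison map}
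\begin{equation}\label{comp}
\Hb^k(G)\longrightarrow \Hc^k(G).
\end{equation}
Problem A of Monod's ICM address \cite{MonICM} asks whether (\ref{comp}) is always an isomorphism, and the positive answer is known as Monod's conjecture. To our knowledge it has not been established in all degrees for any non-compact simple Lie group. Even for $SL(2,\R)$ the known results stop at degree four.

In this paper we prove the conjecture for all simple groups of real rank one (Theorem 3), and then for all semisimple groups whose simple factors have rank at most one (Theorem 4). Simple groups of higher rank are not treated.

Our point of view has a parallel in the trigonometry of Hermitian spaces developed by Ortega and Santander \cite{OS}. They regard a triangle as a loop. Each side carries a transport generated by a one-parameter group of translations, and a single equation records the {\em excess} left after going around the loop. The symplectic area appears in this way, as an excess of phases, and the computation is the same for a whole family of spaces. In \cite{OS} the transports are isometries. Here they will be real numbers, constructed from an arbitrary bounded cocycle.

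The approach has three main features. {\em First}, in any degree the obstruction to a bounded primitive is the excess of such a transport around one triangle, the remaining vertices being parameters. {\em Second}, this excess need only be estimated when all the vertices lie near one geodesic, in their natural order. This reduction adapts an idea of Bucher and Monod for trees \cite{BuMo}. {\em Third}, in that position the transport is a Lipschitz function of the geodesic, although it is defined through an invariant mean. The reason is that conjugation by translations contracts the horospherical subgroup. This is the key new observation.

Section 2 reviews earlier results, and Section 3 describes the spaces and the standard facts that we use. The loop equation is derived and estimated in Section 4. Section 5 carries out the reduction to nearly collinear simplices. Section 6 puts both parts together and lists the cohomology rings.

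\section{A review on the comparison map}

Dupont \cite{Dup1} made van Est's description of $\Hc^*(G)$ explicit by integrating invariant forms over geodesic simplices, and asked whether the resulting cocycles are bounded \cite{Dup2}. In rank one they are, because simplices of dimension at least two have bounded volume in negative curvature \cite{Gro,IY}. So in rank one (\ref{comp}) is onto, and the problem is its injectivity. Surjectivity is also known for groups of Hermitian type, by Hartnick and Ott \cite{HO1}.

Injectivity has been obtained one degree at a time. Burger and Monod proved it in degree two for all $G$ \cite{BM1}. In degree three, the cases of $SL(2,\C)$ and $SL(2,\R)$ rest on the five-term equation of the dilogarithm, and are due to Bloch \cite{Blo} and to Burger and Monod \cite{BM2}. Pieters treated degree three for $SO_0(n,1)$ \cite{Pie}. Hartnick and Ott proved $\Hb^4(SL(2,\R))=0$ by solving a system of partial differential equations \cite{HO2}, and Ott extended that method to a restricted kind of classes in higher degrees \cite{Ott}. Bucher and Savini obtained degree three for the complex hyperbolic spaces and degree four for the real ones \cite{BS}.

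More is known over non-archimedean fields. Bucher and Monod \cite{BuMo} showed that bounded cohomology of a group acting on a tree can be computed with {\em aligned} tuples, those lying on a geodesic, and deduced vanishing in all positive degrees for $SL_2$. Monod extended this to algebraic groups of any rank \cite{MonFlat}. In a hyperbolic space aligned tuples cannot suffice, since area and volume vanish on them. They have to be thickened, and the difficulty is then to control a cocycle on the thickened tuples.

We also use two classical devices: the descent between cochains and forms that underlies van Est's theorem, and integration along geodesics with bounded defect on triangles, as in Barge and Ghys \cite{BG}.

\section{The family of rank-one spaces and their cochains}

\subsection{Spaces and translations}

Until Section 6.3, $G$ is a connected simple Lie group of real rank one with finite centre. Its symmetric space $X$ is a real, complex, quaternionic or octonionic hyperbolic space, scaled to have sectional curvature at most $-1$. The group is transitive on the unit tangent bundle $T^1X$ and on the boundary $\partial X$. For $v\in T^1X$, let $\gamma_v$ be its geodesic and $v^-=\gamma_v(-\infty)$. We put
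\[
d(v,v')=d(\gamma_v(0),\gamma_{v'}(0))+d(\gamma_v(1),\gamma_{v'}(1)).
\]
This invariant distance is locally bi-Lipschitz to a Riemannian one.

Fix $v_0\in T^1X$ with foot $o$. Its geodesic is $t\mapsto e^{tP}o$, where $P$ generates the translations along it. Let $\xi_0=v_0^-$, and let $\mathfrak n$ be the sum of the eigenspaces of ${\rm ad}\,P$ with positive eigenvalue. We need three standard facts.

\noindent$\bullet$ The stabilizer $Q$ of $\xi_0$ is a compact extension of a solvable group, hence amenable.

\noindent$\bullet$ The map $Y\mapsto e^Y\xi_0$ is a diffeomorphism from $\mathfrak n$ onto a neighbourhood of $\xi_0$ in $\partial X$. The map $v\mapsto v^-$ is smooth.

\noindent$\bullet$ For a norm on $\mathfrak n$ in which the eigenspaces are orthogonal,
\begin{equation}\label{contr}
e^{-tP}e^{Y}e^{tP}=e^{Y_t},\qquad |Y_t|\le |Y|\qquad (Y\in\mathfrak n,\ t\ge0).
\end{equation}

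We also need one trigonometric estimate. Let two unit speed segments $\gamma_1,\gamma_2$ start at the same point, have lengths $L_1,L_2$, and end at distance $c\le D$ from each other. The angle $\alpha$ of the comparison triangle in the hyperbolic plane satisfies
\[
\sinh^2\tfrac c2=\sinh^2\tfrac{L_1-L_2}2+\sinh L_1\sinh L_2\,\sin^2\tfrac\alpha2 .
\]
Since $X$ is CAT$(-1)$, for $0\le t\le L:=\min(L_1,L_2)$ we obtain
\begin{equation}\label{thin}
d(\gamma_1(t),\gamma_2(t))\le 2\sinh t\,\sin\tfrac\alpha2\le 2\sinh\tfrac D2\; e^{t-L}.
\end{equation}

\subsection{Cochains, smoothing and straight simplices}

A {\em $k$-cochain} will be a $G$-invariant Borel function on $X^{k+1}$, with coboundary
\[
\delta f(x_0,\dots,x_{k+1})=\sum_i(-1)^if(x_0,\dots,\widehat{x_i},\dots,x_{k+1}).
\]
We use the same operator $\delta$ on functions that are not invariant. A function of no variables is a constant, and $\delta$ sends it to the constant function of one variable. The continuous cochains compute $\Hc^*(G)$, the bounded continuous ones compute $\Hb^*(G)$, and the inclusion induces (\ref{comp}) \cite{MonBook}.

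Choose a smooth probability kernel $\rho(x,y)$ that depends only on $d(x,y)$ and vanishes for $d(x,y)\ge1$. Given points $x_i$, let $y_i$ be independent random points with densities $\rho(x_i,\cdot)$. For a bounded $k$-cochain put
\[
Sf(x_0,\dots,x_k)=\mathbb E f(y_0,\dots,y_k),\qquad
Tf(x_0,\dots,x_{k-1})=\sum_i(-1)^i\,\mathbb E f(x_0,\dots,x_i,y_i,\dots,y_{k-1}).
\]
Then $S\delta=\delta S$ and $S-1=\delta T+T\delta$. Both operators preserve boundedness and continuity. The function $Sf$ is {\em regular}: it is smooth, and it is bounded together with its covariant derivatives of each order. Hence every bounded class has a regular representative. Moreover, if a continuous bounded cocycle $f$ equals $\delta c$ with $c$ bounded and only Borel, then $f=\delta(Sc-Tf)$. So {\em bounded Borel primitives suffice}.

Let $[x_0,\dots,x_j]$ be the straight simplex obtained by iterated geodesic coning. Its faces are the straight simplices of the subtuples. For $j\ge2$ its volume is at most $\pi/(j-1)!$ \cite{IY}. For an invariant $k$-form $\omega$ put
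\[
I(\omega)(x_0,\dots,x_k)=\int_{[x_0,\dots,x_k]}\omega .
\]
Invariant forms on $X$ are closed, and $\omega\mapsto[I(\omega)]$ is an isomorphism from the invariant $k$-forms onto $\Hc^k(G)$ \cite{Dup1}. The cocycle $I(\omega)$ is bounded when $k\ge2$.

Finally we make precise what nearly collinear means. A tuple $(x_0,\dots,x_q)$ in a metric space is {\em $R$-monotone} if
\begin{equation}\label{mono}
d(x_i,x_j)+d(x_j,x_l)\le d(x_i,x_l)+R\qquad\hbox{whenever } i\le j\le l .
\end{equation}
This condition is closed. It is preserved by omitting or repeating an entry and by reversing the order. The reversal
\[
r(x_0,\dots,x_q)=(-1)^{q(q+1)/2}(x_q,\dots,x_0)
\]
is a chain map and an involution on real chains of ordered tuples.

For an $R$-monotone tuple in $X$ there are a unit speed geodesic line $\ell$ and numbers $t_0\le\dots\le t_q$ with
\begin{equation}\label{line}
d(x_j,\ell(t_j))\le D\qquad(0\le j\le q),
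\end{equation}
where $D$ depends only on $R$. Indeed, take $\ell$ starting at $x_0=\ell(0)$ and passing through $x_q$. By hyperbolicity $x_j$ is within $R/2+c_0$ of $[x_0,x_q]$, with $c_0$ a universal constant. The number $t_j=\max_{i\le j}d(x_0,x_i)$ is within $R$ of $d(x_0,x_j)$, so $D=2R+2c_0$ works.

\section{The loop equation of a bounded cocycle}

Throughout this section $f$ is a regular cocycle of degree $k\ge2$. The symbol $O(1)$ denotes a quantity bounded in terms of $f$ and $X$ alone.

\subsection{Reduction to an integral along one side}

For a smooth function $g$ on $X^{j+1}$ define a $j$-form by differentiating along the diagonal:
\[
(\mathcal Dg)_p(v_1,\dots,v_j)=\sum_{\pi}{\rm sgn}(\pi)\,\partial_{1,v_{\pi(1)}}\cdots\partial_{j,v_{\pi(j)}}\,g(p,\dots,p),
\]
where $\partial_{i,v}$ acts on the variable numbered $i$, counting from $0$. Thus $\mathcal D(g_0\otimes\dots\otimes g_j)=g_0\,dg_1\wedge\dots\wedge dg_j$, and $\mathcal D\delta=d\mathcal D$. For $0\le j\le k$ and $y\in X^{k-j}$, let $\omega_j(y)$ be the $j$-form obtained by applying $\mathcal D$ to the first $j+1$ variables of $f(\cdot,\dots,\cdot,y)$. These forms are bounded uniformly in $y$ and depend equivariantly on $y$. In particular $\omega_k$ is an invariant form.

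Split the variables in $\delta f=0$ into the first $j+2$ and the rest, and apply $\mathcal D$ to the first group. With $\delta$ acting on the parameters $y$, this gives
\begin{equation}\label{desc}
d\omega_j=(-1)^{j+1}\delta\omega_{j+1}\quad(0\le j<k),\qquad \delta\omega_0=f ,
\end{equation}
where the last identity holds at every point of $X$. Define the cochains
\[
b_j(x_0,\dots,x_{k-1})=\int_{[x_0,\dots,x_j]}\omega_j(x_j,\dots,x_{k-1}),\qquad
c_j(x_0,\dots,x_k)=\int_{[x_0,\dots,x_j]}\delta\omega_j(x_j,\dots,x_k).
\]
Stokes' theorem and (\ref{desc}) yield
\[
\delta b_j=\int_{[x_0,\dots,x_{j+1}]}d\omega_j(x_{j+1},\dots,x_k)+(-1)^jc_j=(-1)^j(c_j-c_{j+1}).
\]
As $c_0=f$ and $c_k=I(\omega_k)$, the alternating sum telescopes:
\begin{equation}\label{tele}
f=I(\omega_k)+\delta c-\delta b_1,\qquad c:=\sum_{0\le j<k,\ j\ne1}(-1)^jb_j .
\end{equation}
The cochain $b_0$ is a value of $f$, and for $j\ge2$ the cochain $b_j$ is bounded by the volume estimate. So $c$ is bounded. The only term that may be unbounded is $b_1$, an integral along the side $[x_0,x_1]$.

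\subsection{Transport along a side, and the loop excess}

Let $m$ be a left invariant mean on the bounded continuous functions on $Q$. For $y\in X^k$ set
\[
F_{\xi_0}(y)=m\big(q\mapsto f(qo,y)\big).
\]
This function is $Q$-invariant, and the cocycle equation gives $\delta F_{\xi_0}=f$. It is also regular. Indeed $y\mapsto f(\cdot\,o,y)$ is a smooth map into the Banach space $C_b(Q)$ with bounded derivatives, and $m$ is a bounded linear functional. Put $F_{g\xi_0}(gy)=F_{\xi_0}(y)$. We get one primitive $F_\xi$ of $f$ for each $\xi\in\partial X$, all with the same bounds, and jointly smooth in $(\xi,y)$.

For $v\in T^1X$ with foot $p$, and $z\in X^{k-2}$, define
\begin{equation}\label{theta}
\theta(v;z)=\frac{d}{dt}\Big|_{t=0}F_{v^-}\big(p,\gamma_v(t),z\big).
\end{equation}
This function is bounded, continuous and $G$-invariant. The {\em transport} from $x$ to $x'$, with parameters $z$, is
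\[
\Theta(x,x';z)=\int_0^{d(x,x')}\theta(\dot\gamma(t);z)\,dt,
\]
where $\gamma$ is the unit speed segment from $x$ to $x'$.

For $y\in X^{k-1}$, the equation $\delta F_\xi=f$ reads
\[
f(p,p',y)=F_\xi(p',y)-F_\xi(p,y)+\delta\big(F_\xi(p,p',\cdot)\big)(y).
\]
Take $\xi=v^-$ and differentiate with respect to $p'$, at $p'=p$, in the direction $v$:
\[
\omega_1(y)(v)=\partial_vF_\xi(\cdot,y)+\delta\big(\theta(v;\cdot)\big)(y).
\]
The point $v^-$ stays fixed as $v$ moves along its geodesic. So when we integrate from $x_0$ to $x_1$, the first term contributes $F_\xi(x_1,y)-F_\xi(x_0,y)=O(1)$. Hence
\begin{equation}\label{b1}
b_1(x_0,\dots,x_{k-1})=\delta\big(\Theta(x_0,x_1;\cdot)\big)(x_1,\dots,x_{k-1})+O(1).
\end{equation}

If $k=2$ there are no parameters, and $\theta$ is a constant $\lambda$ by transitivity. Then
\begin{equation}\label{k2}
b_1(x_0,x_1)=\lambda\, d(x_0,x_1)+O(1).
\end{equation}

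If $k\ge3$, introduce the cochain $\psi(x_0,\dots,x_{k-2})=\Theta(x_0,x_1;x_1,\dots,x_{k-2})$. Write $z=(x_2,\dots,x_{k-1})$ and
\[
\Sigma=\sum_{i=2}^{k-1}(-1)^i\,\Theta(x_0,x_1;x_1,\dots,\widehat{x_i},\dots,x_{k-1}).
\]
Then $\delta\psi=\Theta(x_1,x_2;z)-\Theta(x_0,x_2;z)+\Sigma$, while (\ref{b1}) says that $b_1=\Theta(x_0,x_1;z)-\Sigma+O(1)$. Adding them we arrive at the {\em loop equation}
\begin{equation}\label{loop}
b_1+\delta\psi=\Delta+O(1),\qquad
\Delta:=\Theta(x_0,x_1;z)+\Theta(x_1,x_2;z)-\Theta(x_0,x_2;z).
\end{equation}
We call $\Delta$ the {\em loop excess}. It compares the transport along two sides of the triangle $x_0x_1x_2$ with the transport along the third.

\subsection{The excess of a nearly collinear loop}

The excess vanishes when $x_1$ lies on $[x_0,x_2]$. To estimate it near this case we must know how $\theta$ varies with $v$. This requires moving the boundary point in (\ref{theta}), and for general $z$ we have no uniform control of that. The situation is better when $z$ lies ahead of $v$.

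\stat{Lemma 1}{For each $D$ there is a constant $C$ such that
\[
|\theta(v';z)-\theta(v;z)|\le C\,d(v,v')
\]
for all $v,v'\in T^1X$, whenever every entry of $z$ is within $D$ of the ray $\gamma_v([0,\infty))$.}

\pf By invariance we may take $v=v_0$. Since $\theta$ is bounded, we may also assume that $\varepsilon=d(v_0,v')$ is small. Below, $C$ denotes constants that depend only on $f$, $X$ and $D$.

Write $(v')^-=n\xi_0$ with $n=e^Y$, $Y\in\mathfrak n$ and $|Y|\le C\varepsilon$. By invariance,
\[
\theta(v';z)=\theta(n^{-1}v';n^{-1}z).
\]
The vector $n^{-1}v'$ has backward endpoint $\xi_0$, and it is within $C\varepsilon$ of $v_0$. An entry of $z$ has the form $e^{tP}w$ with $t\ge0$ and $d(w,o)\le D$. By (\ref{contr}),
\[
d(n^{-1}e^{tP}w,\,e^{tP}w)=d(e^{-Y_t}w,w)\le C|Y_t|\le C\varepsilon ,
\]
uniformly in $t$. So $\theta(v';z)$ and $\theta(v_0;z)$ are first derivatives of the {\em same} function $F_{\xi_0}$, taken at points and in directions that differ by at most $C\varepsilon$. The second derivatives of $F_{\xi_0}$ are bounded, and the claim follows. \qed

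\stat{Lemma 2}{Let $\ell$ be a unit speed geodesic line and $s\le s'$. Suppose that $d(x,\ell(s))\le D$ and $d(x',\ell(s'))\le D$, and that every entry of $z$ is within $D$ of $\ell([s',\infty))$. Then
\[
\Big|\Theta(x,x';z)-\int_s^{s'}\theta(\dot\ell(t);z)\,dt\Big|\le C,
\]
where $C$ depends only on $f$, $X$ and $D$.}

\pf If $s'-s\le2D+1$, both terms are bounded. Otherwise let $\sigma$ be the segment from $\ell(s)$ to $x'$, parametrized so that $\sigma(s)=\ell(s)$. Then $x'=\sigma(s'')$ with $|s''-s'|\le D$. Let $\gamma$ be the segment from $x$ to $x'$, parametrized so that $\gamma(s'')=x'$. Its initial parameter is within $D$ of $s$.

Apply (\ref{thin}) to $\ell$ and $\sigma$ from their common point $\ell(s)$, and to $\sigma$ and $\gamma$ backwards from their common point $x'$. For $s+D\le t\le s'-D$ this gives
\[
d(\gamma(t),\ell(t))\le C\,(e^{t-s'}+e^{s-t}).
\]
Hence $d(\dot\gamma(t),\dot\ell(t))$ obeys a bound of the same form on $[s+D,\,s'-D-1]$. On this interval Lemma 1 applies with $v=\dot\ell(t)$, and the integral of $e^{t-s'}+e^{s-t}$ is at most $2$. The remaining parts of the two integrals are over intervals of bounded length. \qed

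Now let $k\ge3$ and let $(x_0,\dots,x_{k-1})$ be $R$-monotone. Choose $\ell$ and $t_j$ as in (\ref{line}). All the entries of $z=(x_2,\dots,x_{k-1})$ are within $D$ of $\ell([t_2,\infty))$, so Lemma 2 applies to the three sides in (\ref{loop}). It replaces the three transports by integrals of one function over $[t_0,t_1]$, $[t_1,t_2]$ and $[t_0,t_2]$. These cancel, and therefore
\begin{equation}\label{exc}
|\Delta|\le 3C\qquad\hbox{on $R$-monotone tuples.}
\end{equation}
The results of this section combine as follows.

\stat{Theorem 1}{Let $f$ be a regular cocycle of degree $k\ge2$. There are an invariant $k$-form $\omega$, a bounded $(k-1)$-cochain $c$ and a $(k-1)$-cochain $u$ such that
\[
f=I(\omega)+\delta c-\delta u ,
\]
and such that, for every $R$, the cochain $u+u\circ r$ is bounded on the $R$-monotone tuples.}

\pf Use (\ref{tele}) with $\omega=\omega_k$. For $k=2$ take $u=b_1$. By (\ref{k2}), $u(x_0,x_1)-u(x_1,x_0)$ is bounded. For $k\ge3$ take $u=b_1+\delta\psi$, so that $\delta u=\delta b_1$. By (\ref{loop}) and (\ref{exc}), $u$ is bounded on $R$-monotone tuples. So is $u\circ r$, since reversal preserves them. \qed

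\section{Reduction to nearly collinear simplices}

This section concerns only chains. For a subset $Y$ of a metric space, let $M^R(Y)$ be the complex of real chains spanned by the $R$-monotone tuples of points of $Y$. A chain is {\em symmetric} if it is fixed by $r$. The chain map $\frac12(1+r)$ is a projection onto the symmetric chains.

\subsection{Trees}

The following is the acyclicity of the aligned complex of \cite{BuMo}, in the form that we need.

\stat{Lemma 3}{Let $V$ be the vertex set of a finite metric tree. Every symmetric cycle of positive degree in $M^0(V)$ is the boundary of a symmetric chain in $M^0(V)$.}

\pf The tuples with two equal consecutive entries span an acyclic subcomplex, as in any simplicial set, and this subcomplex is invariant under $r$. Taking symmetric parts is exact, so we may divide by it. The remaining $0$-monotone tuples have distinct entries, which lie in order on a segment.

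Let $\mathcal A(V)$ be the simplicial complex of the subsets of $V$ that lie on a segment. Such a subset, if it has at least two elements, has exactly two monotone orderings. Each is the reverse of the other, and $(-1)^{q(q+1)/2}$ is the sign of the reversing permutation. So the symmetric part of the quotient is the oriented chain complex of $\mathcal A(V)$.

Let $x$ be a leaf, with neighbour $x'$. Adding $x'$ to a simplex that contains $x$ gives a simplex, so the link of $x$ is a cone. Therefore $\mathcal A(V)$ deformation retracts onto $\mathcal A(V\setminus\{x\})$. By induction it is contractible. \qed

\subsection{Finite configurations in $X$}

Let $Y=(y_1,\dots,y_n)$ be a list of points of $X$. Let $y_{ij}$ be the point of $[y_1,y_i]$ whose distance to $y_1$ is the Gromov product
\[
\tfrac12\big(d(y_1,y_i)+d(y_1,y_j)-d(y_i,y_j)\big).
\]
The list $\widehat Y=(y_{ij})$ depends continuously and equivariantly on $Y$. It contains $Y$, because $y_{ii}=y_i$.

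\stat{Lemma 4}{For all $n$ and $R$ there is an $R'\ge R$ such that, for every list $Y$ of $n$ points, every symmetric cycle of positive degree in $M^R(Y)$ is the boundary of a symmetric chain in $M^{R'}(\widehat Y)$.}

\pf We use Gromov's approximation by trees \cite[Chap.~2, Th.~12]{GH}. There is a map $\tau$ from the union of the segments $[y_1,y_i]$ onto a finite metric tree, which is isometric on each segment and satisfies
\[
d(a,b)-c_1\le d(\tau a,\tau b)\le d(a,b),
\]
with $c_1$ depending only on $n$. As vertex set $V$ of the tree take $\tau(Y)$ together with the branch points. There are at most $2n$ vertices.

Each $w\in V$ is the median of $\tau y_1,\tau y_i,\tau y_j$ for some $i,j$. Choose such a pair and put $s(w)=y_{ij}$. Then $d(\tau s(w),w)\le c_1/2$. Consequently $s:V\to\widehat Y$ changes distances by at most $2c_1$, and $d(s\tau y,y)\le2c_1$ for $y\in Y$.

Put $R_1=R+c_1$. Collapse all the edges of length at most $R_1/2$. This gives a tree with vertex set $V'$ and a map $\kappa:V\to V'$, whose fibres have diameter at most $nR_1$. Choose a section $\iota$ of $\kappa$, and set
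\[
a=\kappa\tau:Y\to V',\qquad e=s\iota:V'\to\widehat Y,\qquad R_2=2nR_1+6c_1 .
\]
These maps have three properties.

\noindent$\bullet$ {\em The map $a$ sends $R$-monotone tuples to $0$-monotone ones.} The image under $\tau$ is an $R_1$-monotone tuple $(w_i)$. For $i\le j\le l$, the path from $w_j$ to the segment $[w_i,w_l]$ has length at most $R_1/2$, so all its edges are collapsed.

\noindent$\bullet$ {\em The map $e$ sends $0$-monotone tuples to $R_2$-monotone ones.} If $w'$ lies between $w$ and $w''$ in $V'$, then $[\iota w,\iota w'']$ meets the fibre of $w'$, and so passes within $nR_1$ of $\iota w'$. Applying $s$ adds at most $6c_1$ to the defect in (\ref{mono}).

\noindent$\bullet$ {\em We have $d(ea(y),y)\le R_2$ for $y\in Y$.} Indeed this distance is at most $nR_1+4c_1$.

Let $R'=R+6R_2$. By the third property the prism operator
\[
\Pi(x_0,\dots,x_q)=\sum_i(-1)^i\big(x_0,\dots,x_i,ea(x_i),\dots,ea(x_q)\big)
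\]
maps $M^R(Y)$ into $M^{R'}(\widehat Y)$. If $\zeta$ is a symmetric cycle, then $ea(\zeta)-\zeta=\partial\Pi\zeta$. By Lemma 3, $a(\zeta)=\partial\eta$ for some $\eta\in M^0(V')$. Hence $\zeta=\partial\big(e(\eta)-\Pi\zeta\big)$, and applying $\frac12(1+r)$ makes this filling symmetric. \qed

\subsection{A bounded chain map}

Call a linear operator on the chains of $X$ {\em tame} if, in each degree, it has the form
\[
\sigma\longmapsto\sum_{\alpha=1}^N\lambda_\alpha(\sigma)\,\sigma_\alpha(\sigma).
\]
Here $N$ depends only on the degree, the $\lambda_\alpha$ are bounded invariant Borel functions of the tuple $\sigma$, and the tuples $\sigma_\alpha$ are equivariant Borel functions of $\sigma$. Composition with a tame operator takes cochains to cochains, and bounded cochains to bounded cochains.

\stat{Theorem 2}{There are numbers $R_q$, a tame chain map $\varphi$ and a tame operator $h$ of degree one such that
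\[
1-\varphi=\partial h+h\partial ,
\]
and such that $\varphi$ sends every tuple of degree $q$ to a symmetric chain in $M^{R_q}(X)$.}

\pf Set $\varphi(x)=x$ and $\varphi(x_0,x_1)=\frac12\big((x_0,x_1)-(x_1,x_0)\big)$. Let $q\ge2$, and suppose that $\varphi$ has been defined in lower degrees. For a tuple $\sigma$ of degree $q$, the chain $\zeta=\varphi(\partial\sigma)$ is a symmetric cycle in $M^{R_{q-1}}(Y)$. Here $Y$ lists the entries of all the tuples that occur in the formulas for $\varphi$ on the faces of $\sigma$. This list is an equivariant Borel function of $\sigma$, and its length $n$ depends only on $q$. Let $R_q$ be the number given by Lemma 4 for $n$ and $R_{q-1}$.

The {\em type} of $\sigma$ records which entries of $\widehat Y$ coincide, which tuples of degree $q-1$ in $Y$ are $R_{q-1}$-monotone, and which tuples of degree $q$ in $\widehat Y$ are $R_q$-monotone. It is an invariant Borel function with finitely many values. The type determines the space of symmetric cycles of degree $q-1$ in $M^{R_{q-1}}(Y)$, the space of symmetric chains of degree $q$ in $M^{R_q}(\widehat Y)$, and the boundary map on the latter.

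For each type that occurs, Lemma 4 lets us fix a linear map from the first space to the second which is a right inverse of $\partial$. Define $\varphi(\sigma)$ as the image of $\zeta$ under this map. Only finitely many linear maps are used, so $\varphi$ is tame in degree $q$.

Finally put $h=0$ in degree zero, and inductively
\[
h(\sigma)=x_0*\big(\sigma-\varphi\sigma-h\partial\sigma\big),
\]
where $x_0$ is the first entry of $\sigma$ and $x_0*$ inserts it at the front of each tuple. The chain in brackets is a cycle, so it equals $\partial h(\sigma)$. The operator $h$ is tame by induction. \qed

\section{The bounded cohomology of the rank-one groups}

\subsection{The comparison map}

Let $f$ be a regular cocycle of degree $k\ge2$, and write $f=I(\omega)+\delta c-\delta u$ as in Theorem 1. The cochain $\delta u$ is bounded, because the other three terms are. By Theorem 2,
\[
u=u\circ\varphi+(\delta u)\circ h+\delta(u\circ h).
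\]
The second term on the right is bounded, since $h$ is tame. So is the first, because $\varphi$ takes symmetric monotone values and hence $u\circ\varphi=\frac12(u+u\circ r)\circ\varphi$. The third term disappears when we apply $\delta$. We conclude that
\begin{equation}\label{final}
f=I(\omega)+\delta\big(c-u\circ\varphi-(\delta u)\circ h\big),
\end{equation}
and the cochain in brackets is bounded. This is our main result.

\stat{Theorem 3}{Let $G$ be a connected simple Lie group of real rank one with finite centre. Then the comparison map $\Hb^k(G)\to\Hc^k(G)$ is an isomorphism for every $k\ge0$.}

\pf In degree zero both sides are $\R$. In degree one both vanish, since $G$ has no non-zero continuous homomorphism to $\R$. Let $k\ge2$. By (\ref{final}) and Section 3.2, every class in $\Hb^k(G)$ is represented by some $I(\omega)$. So the map $\omega\mapsto[I(\omega)]$ from invariant $k$-forms to $\Hb^k(G)$ is onto. Its composition with the comparison map is the van Est isomorphism. Therefore both maps are isomorphisms. \qed

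\subsection{The four special cases}

The comparison map respects cup products, and the invariant forms on $X$ form the cohomology ring of its compact dual. Theorem 3 thus gives the rings in Table 1.

\begin{table}[h]
\centering
\caption{Continuous bounded cohomology rings of the rank-one groups ($n\ge2$).}
\medskip
\begin{tabular}{llll}
\hline
Space & Group & $\Hb^*(G)$ & Degree of the generator\\
\hline
$\R H^n$ & $SO_0(n,1)$ & $\R[x]/(x^2)$ & $n$ (volume)\\
$\C H^n$ & $SU(n,1)$ & $\R[x]/(x^{n+1})$ & $2$ (symplectic area)\\
$\mathbb HH^n$ & $Sp(n,1)$ & $\R[x]/(x^{n+1})$ & $4$\\
$\mathbb OH^2$ & $F_{4(-20)}$ & $\R[x]/(x^3)$ & $8$\\
\hline
\end{tabular}
\end{table}

In the complex Hermitian case the generator is the symplectic area $\area$ of a geodesic triangle. For holomorphic curvature $-4$, the mixed phase excess of \cite{OS} equals $\pm2\area$. So this one triangle invariant accounts for all bounded cocycles on any number of points of $\C H^n$. Each of them is a multiple of a cup power of $\area$, up to the coboundary of a bounded cochain.

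The real case includes
\[
\Hb^k(SL(2,\R))=0\quad(k\ge3),\qquad \Hb^k(SL(2,\C))=0\quad(k\ge4).
\]
The essentially bounded invariant functions on the powers of $\partial X$ also compute $\Hb^*(G)$ \cite{BM1,MonBook}. Hence, for $k\ge3$, every bounded measurable M\"obius invariant cocycle on $k+1$ points of the circle is the coboundary of a bounded measurable invariant function of $k$ points.

\subsection{Products}

Finite dimensionality, which Theorem 3 provides, is enough for a K\"unneth formula. Let $G'$ and $G''$ be Lie groups whose continuous bounded cohomology is finite dimensional in each degree. The complex $L^\infty(G'^{\,p+1})^{G'}$ computes $\Hb^*(G')$, and it is the dual of a complex $A_p=L^1(G'^{\,p})$. Define $B_q$ likewise for $G''$. The double complex $L^\infty(G'^{\,p+1}\times G''^{\,q+1})^{G'\times G''}$ computes $\Hb^*(G'\times G'')$ \cite{MonBook}. It is the dual of
\[
E_{p,q}=L^1(G''^{\,q};A_p).
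\]

If a complex of Banach spaces, or its dual, has finite dimensional homology in each degree, then all the differentials have closed range, and the homologies of the two complexes are dual to each other. So $A$ and $B$ have finite dimensional homology. Let $W\subset A$ be spanned by cycles that represent a basis of $H_*(A)$. Then $A/W$ is an exact complex of Banach spaces. By the open mapping theorem it remains exact after applying $L^1(G''^{\,q};\cdot)$. Hence $W\otimes B\to E$ induces an isomorphism on the homology of the total complexes. Dualizing, we find
\begin{equation}\label{kun}
\dim\Hb^k(G'\times G'')=\sum_{p+q=k}\dim\Hb^p(G')\,\dim\Hb^q(G'').
\end{equation}

\stat{Theorem 4}{Let $G$ be a connected semisimple Lie group with finite centre, all of whose simple factors have real rank at most one. Then the comparison map is an isomorphism in every degree.}

\pf Dividing by a compact normal subgroup changes neither cohomology. So we may assume that $G$ is a product of groups $G_i$ as in Theorem 3. The description by invariant forms gives $\Hc^*(G)=\bigotimes_i\Hc^*(G_i)$. Cup products of bounded classes of the factors show that the comparison map is onto. By Theorem 3 and (\ref{kun}), its source and target have the same finite dimension in each degree. \qed

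\section{Overview and concluding remarks}

The proof uses the group in two places. Amenability of the stabilizer of a boundary point produces the primitives $F_\xi$. The horospherical subgroup then moves $\xi$ while hardly moving the points that lie ahead. Everything else holds for negatively curved spaces in general. The second use is what fails for a cocompact lattice, whose bounded cohomology is already infinite dimensional in degree two.

For lattices in products the result does have consequences. Monod proved that, for an irreducible lattice $\Gamma$ in a product $G$ of $l$ non-compact simple Lie groups, restriction $\Hb^k(G)\to H_b^k(\Gamma)$ is an isomorphism for $k<2l$ \cite{MonCrelle}. Theorem 4 computes these spaces when the factors have rank one. For example, let $\Gamma$ be the Hilbert modular group of a totally real field of degree $l\ge2$. In degrees $k<2l$, the space $H^k_b(\Gamma)$ vanishes for odd $k$ and has dimension $\binom l{k/2}$ for even $k$.

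Two questions are left open. We have determined the classes but not their norms, so the simplicial volume of complex hyperbolic manifolds is not computed here. And Monod's conjecture remains to be settled for simple groups of higher rank. There the contraction (\ref{contr}) holds along a whole Weyl chamber, so Lemma 1 has a natural analogue. But straight simplices need not have bounded volume, and the trees of Section 5 would have to be replaced by buildings. The flatmate complex of \cite{MonFlat} is a natural starting point for that extension.

\end{document}
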